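\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\sgn{\operatorname{sgn}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}

\begin{document}

\title[Splitting functions with small spectral norm]{Splitting boolean functions with small spectral norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f:\F_2^n\to\Z$ have spectral norm at most $M$. We give a short proof that
\[ f=\sum_{j=1}^L \pm 1_{H_j}, \]
where the $H_j$ are subgroups and $L\leq 2^{53M^3}$. A small modification gives $L\leq 2^{O(M^2)}$.

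This contains the theorem of Green and Sanders on boolean functions. The proof is a single induction which never leaves the class of integer-valued functions, and its tools are Parseval's identity and the Cauchy--Schwarz inequality.
\end{abstract}

\maketitle

\section{Introduction}

Write $G=\F_2^n$, and for $r\in G$ put $\chi_r(x):=(-1)^{r^Tx}$. The Fourier coefficients and the \emph{spectral norm} of a function $f:G\to\R$ are
\[ \widehat f(r):=\E_{x\in G}f(x)\chi_r(x) \qquad\text{and}\qquad \|f\|_A:=\sum_r|\widehat f(r)|. \]
The indicator function of a subgroup has spectral norm $1$, so a sum of $L$ terms $\pm1_H$ has spectral norm at most $L$. One may ask if there are any other examples.

\begin{question}
Suppose that $f:G\to\{0,1\}$ has $\|f\|_A\leq M$. Is $f$ a sum of $L$ terms $\pm1_H$, with $L$ bounded in terms of $M$ alone?
\end{question}

Green and Sanders \cite[Theorem 1.3]{GS} showed that it is, with $L\leq 2^{2^{CM^4}}$. Our purpose is to give a simpler proof.

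The idea can be seen in an example. Let $G=H\oplus K$ with $H$ and $K$ large, and let us try to recover the two summands of $f=1_H+1_K$. A hyperplane $W\supseteq H$ cuts $f$ into the halves $1_H+1_{K\cap W}$ and $1_{K\setminus W}$. The second is simpler than $f$, but the first is not. However, a translate of the second half is exactly the unwanted term $1_{K\cap W}$. Subtracting this translate from the first half and adding it to the second, we obtain $1_H$ and $1_K$.

It turns out that cutting, with or without such a transfer, splits almost any integer-valued function into two of smaller norm. When it fails, one can lower the norm by subtracting a character restricted to a coset. This leads to the following.

\begin{theorem}[Main theorem]\label{main}
Let $f:G\to\Z$ satisfy $\|f\|_A\leq M$. Then there are subgroups $H_1,\dots,H_L\leq G$, with $L\leq 2^{53M^3}$, such that
\[ f=\sum_{j=1}^L\pm1_{H_j}. \]
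\end{theorem}

\emph{Remarks.} If $M<1$ then $f=0$, and if $M\geq1$ then $53M^3\leq 2^{6M^4}$. The theorem of Green and Sanders therefore follows in full. In \S\ref{sec:remarks}, which is not needed for Theorem \ref{main}, we reduce the exponent from $3$ to $2$.

These results are quantitative forms of Cohen's idempotent theorem \cite{Coh}, and the plan of inducting on the norm is taken from \cite{GS}. The proof there uses the Balog--Szemer\'edi--Gowers theorem and a Freiman-type theorem. Sanders \cite{San} refined it to obtain $L\leq\exp(M^{3+o(1)})$, the best bound we have found in the literature. Another proof was given by Cheung, Hatami, Zhao and Zilberstein \cite{CHZZ}.

The simplest earlier proof known to us is due to Carenini \cite{Car}. It rests on the key lemma of Beke, Goh, Hatami, Jaffe and Naylor, whose paper includes an account of it \cite[\S\S4--5]{BGHJN}. That proof needs no additive combinatorics, applies to all finite groups, and gives $L\leq 2^{O(M^4)}$. It represents $f$ by inner products in a Hilbert space, factors out the periods of $f$, and runs an iteration on convex hulls to find a set of translates of $f$ most of which agree at each point. Their average is then split off. An average of integers need not be an integer, so, as in \cite{GS} and \cite{San}, one must prove a stronger theorem about \emph{almost} integer-valued functions and control an error that grows at every step.

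The pieces in our argument are exactly integer-valued. There is consequently no rounding and no accumulating error, and no inner iteration is needed to keep such an error small. In exchange, the argument is specific to $\F_2^n$.

Cutting along hyperplanes to lower the spectral norm is an idea from computer science, due to Shpilka, Tal and Volk \cite{STV} and to Tsang, Wong, Xie and Zhang \cite{TWXZ}. Part (2) of Lemma \ref{cut} is a variant of their calculation. In \cite{STV} it yields $L\leq\exp(O(M^2+M\log n))$ for boolean functions. The transfer of a translate from one half to the other, which we have not seen elsewhere, is what allows us to remove the dependence on $n$.

\section{Notation}

We average over $G$ and sum over frequencies. Thus $\|g\|_p^p:=\E|g|^p$, $\langle g,g'\rangle:=\E gg'$ and $g*g'(x):=\E_y g(y)g'(x+y)$. The translate $\tau_hg(x):=g(x+h)$ has Fourier coefficients $\chi_s(h)\widehat g(s)$. If $g$ is integer-valued then $|g|\leq g^2\leq g^4$, and in particular
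\begin{equation}\label{integer}
\max_s|\widehat g(s)|\leq\|g\|_1\leq\|g\|_2^2 .
\end{equation}

From now on $f:G\to\Z$ is a function which is not identically zero, and
\[ M:=\|f\|_A,\qquad \sigma:=\E f^2,\qquad q(r):=\sum_s|\widehat f(s)\widehat f(s+r)|. \]
Note that $M\geq\max_x|f(x)|\geq1$. Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{q}
|\langle f^2,\chi_r\rangle|\leq q(r)\leq\sigma, \qquad\text{and clearly}\qquad \sum_r q(r)=M^2 .
\end{equation}

A \emph{signed character} is a function $\psi=\pm\chi_r$. An \emph{atom} is a function $\psi1_K$, where $\psi$ is a signed character and $K$ is a coset of a subgroup.

\section{Cutting along a hyperplane}

A cut is of little use if nearly all of $f$ lies on one side of it, so we first give such cuts a name.

\begin{definition}[One-sided frequencies]
Let $\Gamma$ be the set of signed characters $\psi$ with
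\[ \E f^2(1-\psi)\leq\frac{\sigma}{6M}. \]
We call $r$ \emph{one-sided} if $\chi_r$ or $-\chi_r$ lies in $\Gamma$, and write $R$ for the set of one-sided $r$. Note that $0\in R$.
\end{definition}

\begin{proposition}[Splitting]\label{split}
Suppose that $q(r)>\sigma/(25M^2)$ for some $r\notin R$. Then $f$ is the sum of two integer-valued functions, each of spectral norm at most $M-1/(50M^2)$.
\end{proposition}

This comes from comparing three ways of decomposing $f$.

\begin{lemma}[Three decompositions]\label{cut}
Let $r\neq0$, and put $g_\pm:=f1_{\{\chi_r=\pm1\}}$. There are numbers $d_+,d_-,d_0\geq0$ with the following properties.
\begin{enumerate}
\item For any distinct $i,j\in\{+,-,0\}$, the function $f$ is the sum of two integer-valued functions with spectral norms $M-d_i$ and $M-d_j$.
\item $q(r)\leq(d_++d_-)\sigma$.
\item If $d_\pm\leq1/2$ then $\|g_\mp\|_2^2\leq4Md_0\sigma$.
\end{enumerate}
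\end{lemma}

\begin{proof}
Write $a:=\widehat{g_+}$, $b:=\widehat{g_-}$ and $w:=\min(|a|,|b|)$. Then $\widehat f(s)=a(s)+b(s)$ and $\widehat f(s+r)=a(s)-b(s)$, so
\begin{equation}\label{max}
\|g_++g_-\|_A=\tfrac12\sum\big(|a+b|+|a-b|\big)=\sum\max(|a|,|b|).
\end{equation}
This formula holds for any two real functions supported on opposite sides of the cut. It shows that
\[ d_+:=M-\|g_+\|_A=\sum(|b|-w),\qquad d_-:=M-\|g_-\|_A=\sum(|a|-w). \]
Finally, put
\[ \Phi(h):=\sum_s\sgn\big(a(s)b(s)\big)w(s)\chi_s(h),\qquad d_0:=\max_{h:\,\chi_r(h)=-1}|\Phi(h)|. \]
Exchanging $g_+$ and $g_-$ exchanges $d_+$ and $d_-$ and leaves $d_0$ fixed.

(1) For the pair $d_+,d_-$ use $f=g_++g_-$. By symmetry it remains to treat $d_0,d_-$. Choose $h$ with $\chi_r(h)=-1$ and a sign $\theta$ such that $\theta\Phi(h)=d_0$, and write
\[ f=(g_+-\theta\tau_hg_-)+(g_-+\theta\tau_hg_-). \]
Real numbers $u,v$ satisfy $|u-v|=\max(|u|,|v|)-\sgn(uv)\min(|u|,|v|)$, so the first bracket has norm
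\[ \sum_s|a(s)-\theta\chi_s(h)b(s)|=M-\theta\Phi(h)=M-d_0. \]
The two terms in the second bracket are supported on opposite sides of the cut, and their transforms both have modulus $|b|$. By \eqref{max}, this bracket has norm $\sum|b|=M-d_-$.

(2) We have $|a|+|b|\leq\|f\|_1\leq\sigma$, and therefore
\begin{equation}\label{qab}
q(r)=\sum\big||a|-|b|\big|\,\big(|a|+|b|\big)\leq\sigma\sum\big||a|-|b|\big|=(d_++d_-)\sigma .
\end{equation}

(3) By symmetry suppose that $d_+\leq1/2$, and put $\beta:=\|g_-\|_2^2$. By \eqref{integer} we have $|b|\leq\beta$, so
\[ \beta=\sum|b|w+\sum|b|(|b|-w)\leq\sum|b|w+\beta/2 . \]
The convolution $g_+*g_-$ is supported on $\{\chi_r=-1\}$, whence
\[ \sum|ab|w=\langle\Phi,g_+*g_-\rangle\leq d_0\|g_+\|_1\|g_-\|_1\leq d_0\sigma\beta . \]
Now the Cauchy--Schwarz inequality and $w\leq|a|$ give
\[ \beta^2/4\leq\Big(\sum|b|w\Big)^2\leq\Big(\sum|b|\Big)\Big(\sum|ab|w\Big)\leq Md_0\sigma\beta.\qedhere \]
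\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Put $\epsilon:=1/(50M^2)$ and apply Lemma \ref{cut} to the given $r$. By (1), we are done unless two of $d_+,d_-,d_0$ are less than $\epsilon$. These cannot be $d_+$ and $d_-$, by (2). Nor can they be $d_0$ and $d_\pm$, for then (3) would give
\[ \E f^2(1\mp\chi_r)=2\|g_\mp\|_2^2\leq8M\epsilon\sigma\leq\frac{\sigma}{6M}, \]
and $r$ would be one-sided.
\end{proof}

\section{Concentration on a coset}

We now treat the functions that Proposition \ref{split} does not cover.

\begin{proposition}[Removing an atom]\label{atom}
Suppose that $q(r)\leq\sigma/(25M^2)$ for all $r\notin R$. Then there is an atom $e$ with $\|f-e\|_A\leq M-\frac12$.
\end{proposition}

\begin{proof}
We use only two consequences of the hypothesis and \eqref{q}:
\begin{equation}\label{small}
q(r)\leq\sigma/25\ \text{ for all } r\notin R,\qquad \sum_{r\notin R}q(r)^2\leq\sigma/25 .
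\end{equation}

First, $\Gamma$ is a group under multiplication, by a standard gap argument. If $\psi,\psi'\in\Gamma$ then $1-\psi\psi'\leq(1-\psi)+(1-\psi')$, so $\langle f^2,\psi\psi'\rangle\geq2\sigma/3$. By \eqref{q} and \eqref{small}, one of $\pm\psi\psi'$ lies in $\Gamma$. It must be $\psi\psi'$, because every element of $\Gamma$ has positive inner product with $f^2$. For the same reason $\Gamma$ never contains both $\chi_r$ and $-\chi_r$, so $N:=|\Gamma|=|R|$.

Next we show that $N$ is large. Put $m:=\max_s|\widehat f(s)|$ and expand
\[ \sigma\leq\E f^4=\sum_{r,r',s}\widehat f(s)\widehat f(s+r)\widehat f(s+r')\widehat f(s+r+r'). \]
Each pair $r,r'\in R$ contributes at most $m^2q(r)\leq m^2\sigma$. The absolute values of all the terms with a given $r$ sum to $q(r)^2$, and likewise for $r'$. Hence $\sigma\leq N^2m^2\sigma+2\sigma/25$ by \eqref{small}, and so $Nm\geq9/10$.

Choose a signed character $\psi_0$ with $\langle f,\psi_0\rangle=m$. Since $\sigma=\sum\widehat f(s)^2\leq mM$, every $\psi\in\Gamma$ satisfies
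\[ \langle f,\psi_0\psi\rangle\geq m-\E|f|(1-\psi)\geq m-\frac{\sigma}{6M}\geq\frac{5m}{6}\geq\frac{3}{4N}. \]
As $\Gamma$ is a group, $N^{-1}\sum_{\psi\in\Gamma}\psi$ is the indicator function of the coset on which every $\psi\in\Gamma$ equals $1$. Thus $e:=N^{-1}\sum_{\psi\in\Gamma}\psi_0\psi$ is an atom. Subtracting $e$ from $f$ alters $N$ Fourier coefficients. In each case a modulus $t\geq 3/(4N)$ is replaced by $|t-1/N|\leq t-1/(2N)$, so the spectral norm falls by at least $1/2$.
\end{proof}

\section{The main argument}

\begin{proof}[Proof of Theorem \ref{main}]
We show by induction on $k\geq0$ that an integer-valued function $f$ with $\|f\|_A^3\leq k/50$ is a sum of at most $2^k$ atoms. If $f=0$, as must happen when $k=0$, take the empty sum. Otherwise Proposition \ref{split} or Proposition \ref{atom} applies. In either case $f=f_1+f_2$, where each $f_i$ is an atom or is an integer-valued function with
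\[ \|f_i\|_A^3\leq M^2\Big(M-\frac1{50M^2}\Big)\leq\frac{k-1}{50}. \]
Each $f_i$ is then a sum of at most $2^{k-1}$ atoms, which completes the induction.

An atom is a signed sum of at most two indicators of cosets. If $H$ is a subgroup and $x\notin H$, then $H\cup(x+H)$ is a subgroup and $1_{x+H}=1_{H\cup(x+H)}-1_H$. So an atom is a sum of at most four terms $\pm1_H$. For $f\neq0$ we have $M\geq1$, and we obtain $L\leq4\cdot2^{\lceil50M^3\rceil}\leq2^{53M^3}$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

The induction above asks both pieces to lose the same amount of norm. Allowing one of them to lose less when the other loses more gives a better exponent.

\begin{proposition}
In Theorem \ref{main} one may take $L\leq4\exp(100M^2)$.
\end{proposition}

\begin{proof}
Let $f\neq0$, let $M=\|f\|_A$, and put $\epsilon:=1/(100M)$. We claim that either the conclusion of Proposition \ref{atom} holds, or $f$ is the sum of two integer-valued functions with norms $M-t_1$ and $M-t_2$, where $t_1,t_2>0$ and $t_1t_2\geq\epsilon^2$.

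Suppose there is no such decomposition, and apply Lemma \ref{cut} to any $r\notin R$. Any two of $d_+,d_-,d_0$ have product less than $\epsilon^2$, so two of them are less than $\epsilon$. Suppose these are $d_0$ and $d_+$. Then (3) gives $\|g_-\|_2^2\leq\sigma/25$, so
\[ (d_++d_-)\sigma\geq q(r)\geq\langle f^2,\chi_r\rangle\geq23\sigma/25 \]
and $d_-\geq1/2$. Hence $d_0<2\epsilon^2$, and a second use of (3) gives $2\|g_-\|_2^2\leq16M\epsilon^2\sigma\leq\sigma/(6M)$. This contradicts $r\notin R$. The pair $d_0,d_-$ is excluded in the same way.

Thus $d_++d_-<2\epsilon$, and in particular $q(r)\leq\sigma/25$. The two factors in the first sum in \eqref{qab} are the smaller and the larger of $|\widehat f(s)|$ and $|\widehat f(s+r)|$. The Cauchy--Schwarz inequality therefore gives
\[ q(r)^2\leq(d_++d_-)\sum\big||a|-|b|\big|\big(|a|+|b|\big)^2\leq4\epsilon\sum_s\widehat f(s)^2|\widehat f(s+r)|. \]
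Summing over $r\notin R$ yields $\sum_{r\notin R}q(r)^2\leq4\epsilon\sigma M=\sigma/25$. So \eqref{small} holds, and the claim follows from the proof of Proposition \ref{atom}.

Put $B(t):=\exp(100t^2)$. We show by induction on the integer $|G|\,\|f\|_A$ that $f$ is a sum of at most $B(\|f\|_A)$ atoms, the case $f=0$ being trivial. In the first case of the claim it suffices to note that $1+B(M-\frac12)\leq B(M)$. In the second, $(M-t_i)^2\leq M^2-Mt_i$, and so
\[ \frac{B(M-t_1)+B(M-t_2)}{B(M)}\leq\frac1{1+100Mt_1}+\frac1{1+100Mt_2}\leq1, \]
the last step because $(100Mt_1)(100Mt_2)\geq1$.
\end{proof}

This matches the bound of \cite{STV} with its dependence on $n$ removed, although we do not obtain the parity decision tree constructed there. Our argument also does not address almost integer-valued functions, which are covered by \cite{GS}, \cite{San} and \cite{Car}. We do not know whether $L$ may be taken polynomial in $M$.

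\end{document}
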